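\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[width=16cm,height=22cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\Qat}{Q_{\mathrm{at}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Flat Chern bands and chiral tensor networks\\ without periodicity, via gap-filling}
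\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A quantitative form of the coarse index obstruction to spectral gaps shows that a planar finite-range Hamiltonian, periodic or not, has no isolated flat Chern band. It also shows that an exponentially decaying Chern projection is never a tensor network state of bounded bond dimension. The decay assumption is sharp: for every $\alpha<1$, we construct an exact Gaussian tensor network state with Chern number one whose correlations decay like $e^{-r^\alpha}$.
\end{abstract}

\section*{Introduction}

Let $\cH=\ell^2(\ZZ^2,\CC^N)$ be the Hilbert space of a lattice particle with $N$ orbitals per site. An operator $T$ on $\cH$ has \emph{range} $R$ if its $N\times N$ matrix entries $T(x,y)$ vanish for $|x-y|>R$. A projection $P$ which is a norm limit of finite-range operators has a \emph{coarse index} $\kappa(P)\in\ZZ$, see \S\ref{sec:index}. Up to sign, this is the Chern number when $P$ is periodic, and in general it is the Hall conductance of the state in which $\ran P$ is filled.

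The Landau Hamiltonian in the continuum is local, and each of its levels is an isolated eigenvalue of index $\pm1$. Such a \emph{flat Chern band} also exists on the lattice if hopping with Gaussian tails is allowed \cite{KM}. Strictly local models are subject to two no-go theorems. Chen, Mazaheri, Seidel and Tang \cite{CMST} showed that an isolated flat band of a \emph{periodic} finite-range Hamiltonian has Chern number zero. Dubail and Read \cite{DR,Read} showed that a \emph{periodic} Gaussian tensor network state with non-zero Chern number has no gapped short-range parent Hamiltonian. The examples of such states in \cite{DR,WTSC} have power-law correlations. Both theorems rest on Bloch theory and on the algebra of polynomials in the momenta. They leave open what happens for disordered, quasiperiodic or amorphous systems.

\medskip

We settle both questions. The first theorem survives the loss of periodicity, and even becomes uniform.

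\begin{theorem}\label{thm:flat}
Given $N,R\in\NN$ and $0<g<1$, there is $\delta>0$ with the following property. Let $H$ be a self-adjoint operator on $\cH$ of range $R$ with $\|H\|\leq1$, and suppose that
\[
\spec(H)\cap(E-g,E+g)\subset[E-\delta,E+\delta]
\]
for some $E\in\RR$. Then the spectral projection of $H$ for $(E-g,E+g)$ has index zero. In particular, every isolated eigenvalue of a bounded self-adjoint finite-range operator has an eigenprojection of index zero.
\end{theorem}

For Gaussian tensor networks, defined in \S\ref{sec:networks}, the answer depends on the rate of decay.

\begin{theorem}\label{thm:network}
\leavevmode
\begin{enumerate}
\item[\rm(a)] If the projection $P$ of a Gaussian tensor network satisfies $\|P(x,y)\|\leq Ce^{-\nu|x-y|}$ for some $C,\nu>0$, then $\kappa(P)=0$.
\item[\rm(b)] For every $0<\alpha<1$, there is a Gaussian tensor network with $N=2$ whose projection satisfies $\kappa(P)=1$ and $\|P(x,y)\|\leq Ce^{-|x-y|^\alpha}$.
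\end{enumerate}
\end{theorem}

So chirality does not force a tensor network state to have power-law correlations. The state in (b) is the ground state of the gapped Hamiltonian $1-2P$, whose hopping decays almost exponentially. The obstruction behind (a) excludes non-Gaussian representations of the same states too, see Remark \ref{rem:Schmidt}. Both theorems are stated on $\ZZ^2$ for convenience; other point sets are discussed in Remark \ref{rem:other}.

The closest earlier result without periodicity that we know of is due to Sathe and Roy \cite{SR}. They treat Hamiltonians \emph{all} of whose bands are flat, in which case the spectral projections themselves have finite range. In Theorem \ref{thm:flat}, the rest of the spectrum is arbitrary. The bound on the bandwidth appears to be new for periodic systems as well, since it does not depend on the period. Kapustin and Fidkowski \cite{KF} proved a no-go theorem for commuting projector Hamiltonians, and Li and Mong \cite{LM} proved one for multiscale circuits with a fixed number of orbitals per cell. For recent work on the topology of exactly flat bands, see \cite{Song}.

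Our starting point is the gap-filling argument of Ludewig and Thiang \cite{LT}. They show that a non-zero coarse index prevents a spectral projection from restricting to a projection on a half-plane, and they conclude that the Landau gaps fill up there. By the same argument, the compression of $P$ to a half-plane has all of $[0,1]$ as its spectrum. We ask how \emph{many} eigenvalues this takes on a square of side comparable to $L$. If $P$ decays exponentially, at least $cL\log L$ are needed (Theorem \ref{thm:filling}). A flat band or a tensor network can supply only $O(L)$. The new ingredient is that the index moves these eigenvalues when a flux is threaded through the square, and that their symmetric functions are holomorphic in the flux on a strip of width proportional to $L$.

\medskip

These questions come from two parts of physics. Flat Chern bands are the lattice substitute for Landau levels in the study of the fractional quantum Hall effect. Whether chiral phases can be represented exactly by tensor networks is a basic question about the reach of that method \cite{CPSV}. Our results answer it for Chern insulators of free fermions.

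\medskip

\noindent{\bf Outline.} In \S\ref{sec:filling}, we recall the index and prove the quantitative gap-filling theorem. In \S\ref{sec:multiscale}, we construct a Chern band that is spanned by finitely supported vectors of many different sizes. In \S\ref{sec:main}, we deduce Theorems \ref{thm:flat} and \ref{thm:network}.

\section{Gap-filling for compressions to finite squares}\label{sec:filling}

\subsection{The coarse index}\label{sec:index}

For $\mu>0$, put
\begin{equation}\label{eq:norm}
\|T\|_\mu:=\max\Big\{\sup_x\sum_ye^{\mu|x-y|}\|T(x,y)\|,\ \sup_y\sum_xe^{\mu|x-y|}\|T(x,y)\|\Big\}.
\end{equation}
The operators with $\|T\|_\mu<\infty$ form a Banach $*$-algebra. By Schur's test, $\|T\|$ is at most the geometric mean of the largest unweighted row sum and the largest unweighted column sum. The trace norm satisfies $\|T\|_{\rm tr}\leq N\sum_{x,y}\|T(x,y)\|$.

Two orthogonal projections with compact difference have the relative index
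\[
\ind(P,Q):=\dim\ker(P-Q-1)-\dim\ker(P-Q+1).
\]
It is invariant under unitary conjugation and satisfies $\ind(P,Q)+\ind(Q,Q')=\ind(P,Q')$. It vanishes if $\|P-Q\|<1$, and it equals $\tr(P-Q)$ if $P-Q$ is of trace class \cite{ASS}.

Let $\mathcal A$ be the norm closure of the bounded finite-range operators. Let $U$ be multiplication by $e^{i\theta(x)}$, where $\theta$ is the polar angle and $\theta(0):=0$. It commutes with $\mathcal A$ modulo compact operators. For a projection $P\in\mathcal A$, set
\[
\kappa(P):=\ind(P,U^*PU).
\]
Up to sign, this is the Fredholm index of $PUP+1-P$. Hence $\kappa$ is invariant under translations, and $\kappa(P)=\kappa(Q)$ for projections in $\mathcal A$ with $\|P-Q\|<1$. Complex conjugation reverses its sign. For a periodic projection with smooth symbol, $\kappa$ is the Chern number up to sign \cite{ASS,BES}.

\begin{remark}\label{rem:LT}
The number $\kappa(P)$ is the class of $P$ in the group $K_0(C^*(\RR^2))\cong\ZZ$ used in \cite{LT}, for a suitable choice of generator. Suppose that the compression of $P$ to a half-plane had a spectral gap inside $(0,1)$. Its spectral projection above that gap would lift $P$ modulo operators localized at the boundary. The boundary map would then annihilate $[P]$, and this map is injective \cite{LT}. So $\kappa(P)\neq0$ forces the spectrum to be $[0,1]$. This fact alone cannot prove our theorems, as it also holds for the projection in Theorem \ref{thm:network}(b).
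\end{remark}

\subsection{Cuts and tensor networks}\label{sec:networks}

For a finite set $A\subset\ZZ^2$, let $\chi_A$ be the projection onto $\ell^2(A,\CC^N)$, and let $\partial A$ be the set of edges joining $A$ to $A^c$. For a projection $P$, consider
\begin{equation}\label{eq:TB}
T:=\chi_AP\chi_A\ \text{ on }\ell^2(A,\CC^N),\qquad B:=\chi_AP\chi_{A^c},\qquad T-T^2=BB^*.
\end{equation}
The rank of $B$ is thus the number of eigenvalues of $T$ in $(0,1)$.

A \emph{Gaussian tensor network} with $D<\infty$ modes per bond is a choice of a linear subspace $\mathcal T_x\subset\CC^N\oplus(\CC^D)^4$ at each site $x$. A \emph{solution} consists of vectors $\psi(x)\in\CC^N$ on the sites and $v(e)\in\CC^D$ on the edges, with
\[
\big(\psi(x),(v(e))_{e\ni x}\big)\in\mathcal T_x\qquad\text{for all }x.
\]
The \emph{projection of the network} is the orthogonal projection onto the closure of the space of those $\psi$ that belong to finitely supported solutions. This is the one-particle description of a number-conserving Gaussian fermionic tensor network state (PEPS) of bond dimension $2^D$, compare \cite{KSVC,DR}.

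\begin{lemma}\label{lem:area}
For the projection of such a network, $\rank B\leq D|\partial A|$.
\end{lemma}

\begin{proof}
The solutions with $v=0$ on $\partial A$ have codimension at most $D|\partial A|$. Such a solution remains one when it is set to zero outside $A$, so $(1-P)\chi_A\psi=0$. By density, $(1-P)\chi_AP$ has rank at most $D|\partial A|$. Finally,
\[
(1-P)\chi_AP-P\chi_A(1-P)=[\chi_A,P]=B-B^*,
\]
so both $(1-P)\chi_AP$ and $B$ have half the rank of $[\chi_A,P]$.
\end{proof}

The proof is unchanged if one admits all solutions with $\psi\in\cH$, or all square-summable solutions.

\subsection{Threading a flux}

For the rest of \S\ref{sec:filling}, let $P$ be an orthogonal projection with
\[
\|P\|_{3\mu}\leq K,
\]
and let $A:=\{-L,\dots,L\}^2$. The constants $c,C>0$ may change from line to line. They depend only on $N,\mu,K$, and so does the threshold above which $L$ is called large.

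Fix a smooth $\rho:[0,\infty)\to[0,1]$ that is $0$ on $[0,\frac18]$ and $1$ on $[\frac14,\infty)$. Consider the one-form $a:=\rho(|x|/L)\,d\theta$ on $\RR^2$. It satisfies $|a|\leq\min\{8/L,1/|x|\}$. Its differential is bounded by $C/L^2$ and is supported in the closed disc $\DD$ of radius $L/4$ about the origin. Let $\vartheta(x,y)$ be the integral of $a$ along the segment from $x$ to $y$, and define
\[
P^t(x,y):=e^{it\vartheta(x,y)}P(x,y),\qquad t\in\Omega:=\big\{|\re t|<2L^{3/2},\ |\im t|<\mu L/8\big\}.
\]
We have $|\im t|\,|\vartheta(x,y)|\leq\mu|x-y|$. Hence $\|P^t\|_{2\mu}\leq K$, and $t\mapsto P^t$ is holomorphic for the norm $\|\cdot\|_\mu$. The next lemma corrects $P^t$ to an idempotent, using the formula from Nenciu's magnetic perturbation theory \cite{Nenciu}.

\begin{lemma}\label{lem:family}
For large $L$, there is a holomorphic family of idempotents $P_t$, $t\in\Omega$, self-adjoint for real $t$, such that $P_0=P$, $\|P_t\|_\mu\leq C$, and
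\begin{equation}\label{eq:row}
\sum_y\|(P_t-P^t)(x,y)\|\leq C|t|L^{-2}e^{-\mu\dist(x,\DD)}\qquad(x\in\ZZ^2).
\end{equation}
\end{lemma}

\begin{proof}
Since $P^2=P$, the operator $\Delta_t:=(P^t)^2-P^t$ has the entries
\[
\Delta_t(x,z)=\sum_y\big(e^{it(\vartheta(x,y)+\vartheta(y,z))}-e^{it\vartheta(x,z)}\big)P(x,y)P(y,z).
\]
By Stokes' theorem, $\vartheta(x,y)+\vartheta(y,z)-\vartheta(x,z)$ is the integral of $da$ over the triangle $xyz$. It is at most $CL^{-2}|x-y||y-z|$ in modulus. Write $l:=|x-y|+|y-z|$. The bracket above is then bounded by
\[
C|t|L^{-2}|x-y||y-z|e^{\mu l}\leq C|t|L^{-2}e^{2\mu l}.
\]
It vanishes unless the triangle meets $\DD$, in which case $l\geq\dist(x,\DD)$. Also $l\geq|x-z|$. Since $\|P\|_{3\mu}\leq K$, a factor $e^{-\mu l}$ is left over, and we obtain
\[
\|\Delta_t\|_\mu\leq C|t|L^{-2},\qquad\sum_z\|\Delta_t(x,z)\|\leq C|t|L^{-2}e^{-\mu\dist(x,\DD)}.
\]
In particular, $\|\Delta_t\|_\mu\leq\frac18$ on $\Omega$ for large $L$. Using the binomial series, define
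\[
P_t:=\tfrac12+\big(P^t-\tfrac12\big)(1+4\Delta_t)^{-1/2}.
\]
This is an idempotent because $(P^t-\frac12)^2=\frac14+\Delta_t$. For real $t$ it is self-adjoint, because $\vartheta$ is antisymmetric. Finally, $P_t-P^t=\Delta_tY_t$ with $\|Y_t\|_\mu\leq C$, which gives \eqref{eq:row}.
\end{proof}

Let $T_t:=\chi_AP_t\chi_A$, regarded as a matrix of size $d:=N(2L+1)^2$, and let $n(t):=\tr T_t$. The index enters through the following version of the charge pump of Laughlin and St\v{r}eda \cite{Laughlin,Streda}.

\begin{lemma}\label{lem:pump}
For large $L$, we have $|n(t)-n(0)|\leq C|t|$ on $\Omega$, and
\[
|n(t)-n(0)-\kappa(P)\,t|\leq C\sqrt L\qquad(0\leq t\leq L^{3/2}).
\]
\end{lemma}

\begin{proof}
The diagonal entries of $P^t$ are those of $P$. So $n(t)-n(0)=\tr\chi_A(P_t-P^t)$, and the first claim follows from \eqref{eq:row}.

For real $t$, the operator $P^t-P$ is compact, since $\vartheta(x,y)\to0$ when $x\to\infty$ with $x-y$ bounded. By \eqref{eq:row}, $P_t-P^t$ is of trace class. Thus $P_t$ is a norm continuous path of projections with compact differences, and $\ind(P_t,P)=0$.

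Let $m\in[0,L^{3/2}]$ be an integer. The entries of $P^m$ and $U^{-m}PU^m$ agree unless the segment from $x$ to $y$ meets $\DD$, which requires $|x-y|\geq\dist(x,\DD)$. Their difference therefore has summable entries, and its diagonal is zero. Consequently,
\[
\tr(P_m-P^m)=\tr(P_m-U^{-m}PU^m)=\ind(P_m,P)+\ind(P,U^{-m}PU^m)=m\,\kappa(P).
\]
By \eqref{eq:row}, the sites outside $A$ contribute at most $C$ to the trace on the left. This proves the second claim at the integers, with error $C$. Taking $m=1$ shows that $|\kappa(P)|\leq C$. Cauchy's estimate on discs of radius $\mu L/16$, together with the first claim, gives $|n'(t)|\leq C\sqrt L$ on $[0,L^{3/2}]$. This covers the remaining $t$.
\end{proof}

\subsection{Counting the eigenvalues in the gap}

Put $\varepsilon:=e^{-\mu L/4}$, and let $r$ be the number of eigenvalues of $T=T_0$ in $[\varepsilon,1-\varepsilon]$, counted with multiplicity. Near $\partial A$, the flux can be gauged away locally. So it cannot create many more such eigenvalues.

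\begin{lemma}\label{lem:persist}
For large $L$ and real $t\in\Omega$, all but at most $2r$ eigenvalues of $T_t$ lie within $C\varepsilon$ of $\{0,1\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:TB}, $B$ is within $\sqrt\varepsilon$ of an operator of rank at most $r$. We compare it with $B_t:=\chi_AP_t\chi_{A^c}$. Let $A_+$ and $A_-$ be the parts of $\{x\in A:|x|_\infty>L/2\}$ on which $x_1\geq0$ and $x_1<0$, respectively. The rows of $B_t$ outside $A_+\cup A_-$ form an operator of norm at most $Ce^{-\mu L/2}$. On $A_\pm$ we have $\dist(x,\DD)\geq L/4$, so \eqref{eq:row} and Schur's test give
\[
\|\chi_{A_\pm}(P_t-P^t)\|\leq Ce^{-\mu L/8}=C\sqrt\varepsilon.
\]
Let $\theta_+$ and $\theta_-$ be branches of the polar angle, cut along the negative and the positive horizontal half-axis, respectively. If $x\in A_\pm$ and $|x-y|<L/4$, then the segment from $x$ to $y$ avoids both $\DD$ and the cut. Hence $\vartheta(x,y)=\theta_\pm(y)-\theta_\pm(x)$. The entries with $|x-y|\geq L/4$ contribute at most $Ce^{-\mu L/4}$ in norm. Altogether,
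\[
\Big\|B_t-\sum_\pm\chi_{A_\pm}e^{-it\theta_\pm}Be^{it\theta_\pm}\Big\|\leq C\sqrt\varepsilon.
\]
So $B_t$ is within $C\sqrt\varepsilon$ of an operator of rank at most $2r$. Now use $T_t-T_t^2=B_tB_t^*$.
\end{proof}

Individual eigenvalues need not be holomorphic on $\Omega$. We therefore use the holomorphic functions $p_q$ defined by
\[
\det(1-T_t+\zeta T_t)=\sum_{q=0}^dp_q(t)\,\zeta^q.
\]
For real $t$, the number $p_q(t)$ is the probability that a sum of independent Bernoulli variables equals $q$, where the means of these variables are the eigenvalues of $T_t$. Physically, it is the probability of finding $q$ particles in $A$.

\begin{lemma}\label{lem:bounds}
For large $L$, the following hold.
\begin{enumerate}
\item[\rm(i)] If $t\in\Omega$ is real and $|q-n(t)|\geq2r+L+1$, then $0\leq p_q(t)\leq e^{-\mu L^2/5}$.
\item[\rm(ii)] For all $t\in\Omega$ and all $q$, we have $|p_q(t)|\leq e^{C(L+|t|)}$.
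\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $X$ be the sum of the Bernoulli variables, so that $X$ has mean $n(t)$. Among the variables whose means lie within $C\varepsilon$ of $\{0,1\}$, let $Y$ be the number that take their unlikely value. By Lemma \ref{lem:persist},
\[
|X-n(t)|\leq2r+Y+C\varepsilon d\leq2r+Y+1.
\]
So $X=q$ implies $Y\geq L$. This has probability at most $\binom dL(C\varepsilon)^L\leq(C\varepsilon d)^L\leq e^{-\mu L^2/5}$.

(ii) It suffices to bound the determinant for $\zeta=e^{is}$ with $|s|\leq\pi$. The entire function $\lambda\mapsto e^{-is\lambda}(1-\lambda+e^{is}\lambda)$ equals $1$ at $\lambda=0$ and at $\lambda=1$. It can thus be written as $1+(\lambda-\lambda^2)h_s(\lambda)$, where $h_s$ is entire and is bounded on compact sets uniformly in $s$. Since $\|T_t\|\leq C$, we get $\|h_s(T_t)\|\leq C$ and
\begin{align*}
|\det(1-T_t+e^{is}T_t)|&=\big|e^{isn(t)}\det\big(1+(T_t-T_t^2)h_s(T_t)\big)\big|\\
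&\leq\exp\big(\pi|\im n(t)|+C\|T_t-T_t^2\|_{\rm tr}\big).
\end{align*}
Here $|\im n(t)|\leq C|t|$ by Lemma \ref{lem:pump}. As $P_t$ is an idempotent, $T_t-T_t^2=\chi_AP_t\chi_{A^c}P_t\chi_A$. Its trace norm is at most $C\sum_{x\in A}e^{-\mu\dist(x,A^c)}\leq CL$.
\end{proof}

\begin{theorem}[Quantitative gap-filling]\label{thm:filling}
There are $c,L_0>0$, depending only on $N,\mu,K$, such that the following holds. If $P$ is an orthogonal projection with $\|P\|_{3\mu}\leq K$ and $\kappa(P)\neq0$, and if $L\geq L_0$, then $\chi_AP\chi_A$ has at least $cL\log L$ eigenvalues in $[e^{-\mu L/4},1-e^{-\mu L/4}]$.
\end{theorem}

\begin{proof}
We may assume that $r\leq L\log L$. Choose $q$ with $p_q(0)\geq1/(d+1)$. By Lemma \ref{lem:bounds}(i), $|q-n(0)|<2r+L+1$. Put
\[
l:=4r/L+3,\qquad f(w):=p_q(Lw),\qquad I:=[l,l+1].
\]
For $w\in I$, Lemma \ref{lem:pump} and $|\kappa(P)|\geq1$ give
\[
|n(Lw)-q|\geq(4r+3L)-C\sqrt L-(2r+L+1)\geq2r+L+1.
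\]
Hence $|f|\leq e^{-\mu L^2/5}$ on $I$. On the other hand, $f$ is holomorphic near the closure of the rectangle
\[
\mathcal R:=\{-1<\re w<l+2,\ |\im w|<\mu/16\},
\]
and $|f|\leq e^{CLl}$ there, by Lemma \ref{lem:bounds}(ii).

Let $\omega$ be the harmonic measure of $I$ in $\mathcal R\setminus I$. The part of this domain where $\re w>l-1$ is a translate of a domain that depends only on $\mu$. So $\omega(l-\frac12)\geq c$ by the maximum principle. The segment $[0,l-\frac12]$ stays at distance at least $\min\{\frac12,\frac\mu{16}\}$ from the boundary. Harnack's inequality, applied along it, gives $\omega(0)\geq ce^{-Cl}$. The two-constants theorem \cite[\S4.3]{Ransford} now yields
\[
-\log(d+1)\leq\log|f(0)|\leq CLl-\omega(0)\,\mu L^2/5.
\]
Since $l\leq4\log L+3$, it follows that $e^{Cl}\geq cL/\log L$. For large $L$, this implies $l\geq c\log L$, and hence $r\geq cL\log L$.
\end{proof}

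\section{A multiscale basis for a Chern band}\label{sec:multiscale}

In this section, $N=2$ and $0<\alpha<1$. We fix
\begin{equation}\label{eq:parameters}
\gamma\in(\alpha,1),\qquad\beta:=1-\alpha/\gamma,\qquad\text{and an integer }M\geq2^{\gamma/(\gamma-\alpha)}.
\end{equation}
Constants may now depend on these choices. We write $e_1(x),e_2(x)$ for the standard basis vectors at a site $x$, and $\Qat$ for the projection onto the span of all $e_1(x)$.

That a Chern insulator reproduces itself under a quasi-local renormalization step was observed by Swingle and McGreevy \cite{SM}. Wavelet filters were used for free-fermion renormalization in \cite{Haegeman}. We need a step which is strictly local in the horizontal direction, and which coarsens that direction much faster than the vertical one. This anisotropy is what allows every $\alpha<1$.

\subsection{A pump and its renormalization}

Fix $\gamma'\in(\gamma,1)$, and call a function \emph{regular} if it belongs to the Gevrey class of order $1/\gamma'$. This class contains cut-off functions. It is closed under products and under composition with entire functions. The Fourier coefficients of a regular periodic function are $O(e^{-c|n|^{\gamma'}})$. Choose a regular $s:\RR\to[0,1]$ with $s(k)=0$ for $k\leq-\pi/4$ and $s(k)=1$ for $k\geq\pi/4$.

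On the horizontal chain $\ell^2(\ZZ,\CC^2)$, let $\sigma$ exchange $e_1(n)$ with $e_2(n)$, and let $\sigma'$ exchange $e_2(n)$ with $e_1(n+1)$, for all $n$. The unitaries
\[
u(\tau):=e^{i\pi\tau(1-\sigma')/2}\,e^{i\pi\tau(1-\sigma)/2},\qquad0\leq\tau\leq1,
\]
have range one. They join the identity to $\Sigma:=\sigma'\sigma$, which shifts the first orbital one step to the right and the second one step to the left. As $\Sigma$ commutes with $\Qat$, the family
\[
Q(k):=u(s(k))\,\Qat\,u(s(k))^*,\qquad-\pi\leq k\leq\pi,
\]
equals $\Qat$ for $|k|\geq\pi/4$. This is a Thouless pump \cite{Thouless}. We read $k$ as the vertical momentum, with $\hat f(k)=\sum_{x_2}f(\cdot,x_2)e^{-ikx_2}$, and obtain a periodic projection $Q$ on $\cH$. Its Bloch line bundle is trivialized over $-\pi\leq k\leq\pi$ by $u(s(k))e_1$. The two ends of this trivialization differ by the symbol of the shift, which has winding number $\pm1$. Hence $\kappa(Q)=\pm1$.

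Consider the nested lattices and subspaces
\[
\Lambda_j:=M^j\ZZ\times2^j\ZZ,\qquad\cH_j:=\ell^2(\Lambda_j,\CC^2)\subset\cH,\qquad j\geq0.
\]
Let $Q_j$ be the operator which is the rescaled copy of $Q$ on $\cH_j$ and equals $\Qat$ on $\cH_j^\perp$. We also fix a real, even, regular, $2\pi$-periodic function $m$ with
\[
m(k)^2+m(k+\pi)^2=1,\qquad m=1\text{ on }[0,\tfrac\pi3],\qquad m=0\text{ on }[\tfrac{2\pi}3,\pi].
\]
This is a Meyer filter of Gevrey class, as in \cite{DH}.

\begin{lemma}\label{lem:step}
There is a unitary $G$ on $\cH$ with $Q=GQ_1G^*$, such that
\begin{equation}\label{eq:Gdecay}
G(x,y)=0\ \text{ for }|x_1-y_1|>2M,\qquad\|G(x,y)\|\leq Ce^{-|x_2-y_2|^\gamma}.
\end{equation}
Moreover, if $f\in\cH_1$, then $\widehat{Gf}(k)$ vanishes almost everywhere on the set where $m(k)\hat f(k)=0$.
\end{lemma}

\begin{proof}
Split $f=f_{\rm ev}+f_{\rm odd}$ into its even and odd rows, and define $W$ by
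\[
\widehat{Wf}(k):=\sqrt2\,\big(m(k)\hat f_{\rm ev}(k)+m(k+\pi)\hat f_{\rm odd}(k)\big).
\]
Under $k\mapsto k+\pi$, the function $\hat f_{\rm ev}$ is invariant and $\hat f_{\rm odd}$ changes sign. So $W$ is unitary, because the matrix
\[
\begin{pmatrix}m(k)&m(k+\pi)\\m(k+\pi)&-m(k)\end{pmatrix}
\]
is orthogonal. The operator $W$ commutes with $\Qat$. The symbol of $Q-\Qat$ is supported in $|k|\leq\pi/4$, where $m(k)=1$ and $m(k+\pi)=0$. It follows that $W^*QW$ equals $\Qat$ on the odd rows. On the even rows it has the symbol $Q(k/2)$, where $k\in[-\pi,\pi]$ now denotes the momentum dual to $x_2/2$.

Let $u'(\tau)$ be the copy of $u(\tau)$ on the subchain $M\ZZ$, extended by the identity. The unitary $\Sigma^{-1}u'(1)$ permutes each of the blocks
\[
\{e_1(Mn),\dots,e_1(Mn+M-1)\},\qquad\{e_2(Mn-M+1),\dots,e_2(Mn)\}
\]
cyclically. It therefore equals $e^{iJ}$, for an $M$-periodic self-adjoint $J$ which preserves these blocks and so commutes with $\Qat$. Set
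\[
V(k):=u(s(k/2))\,e^{is(k)J}\,u'(s(k))^*.
\]
Then $V(k)=1$ for $\pi/2\leq|k|\leq\pi$. So $V$ is a regular periodic family of unitaries of range $2M$. It conjugates $u'(s(k))\Qat u'(s(k))^*$, which is the symbol of $Q_1$ on the even rows, into $Q(k/2)$.

Let $V$ act on the even rows by this symbol and on the odd rows by the identity. Then $G:=WV$ satisfies $Q=GQ_1G^*$, and \eqref{eq:Gdecay} follows from regularity and $\gamma<\gamma'$. For $f\in\cH_1$, we have $\widehat{Gf}(k)=\sqrt2\,m(k)V(2k)\hat f(k)$ in terms of the original momentum. This gives the last claim.
\end{proof}

Let $G_j$ be the rescaled copy of $G$ on $\cH_j$, extended by the identity, and let $\Gamma_j:=G_0\cdots G_{j-1}$ with $\Gamma_0:=1$. Then $Q_j=G_jQ_{j+1}G_j^*$, and so $Q=\Gamma_jQ_j\Gamma_j^*$.

\begin{lemma}\label{lem:basis}
The vectors $\varphi_{j,x}:=\Gamma_{j+1}e_1(x)$, for $j\geq0$ and $x\in\Lambda_j\setminus\Lambda_{j+1}$, form an orthonormal basis of $\ran Q$.
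\end{lemma}

\begin{proof}
For $n>j$, we have $\varphi_{j,x}=\Gamma_ne_1(x)$, since $G_i$ fixes $e_1(x)$ when $i>j$. In view of $Q=\Gamma_nQ_n\Gamma_n^*$, the vectors with $j<n$ are orthonormal and lie in $\ran Q$. Their orthogonal complement in $\ran Q$ is contained in $\Gamma_n\cH_n$. By the last claim of Lemma \ref{lem:step}, applied at each scale, the Fourier transform of a vector in $\Gamma_n\cH_n$ vanishes unless
\[
m(k)\,m(2k)\cdots m(2^{n-1}k)\neq0.
\]
For $k\in[-\pi,\pi]$, this condition implies $|k|<2^{-n}\cdot4\pi/3$, by induction on $n$. Hence $\bigcap_n\Gamma_n\cH_n=0$.
\end{proof}

\subsection{Truncation}

Given an integer $R\geq1$, put
\begin{equation}\label{eq:Rj}
i(j):=\lfloor\beta j\rfloor,\qquad R_j:=R\,M^{j-i(j)}.
\end{equation}
By \eqref{eq:parameters}, $R_j^\gamma\geq R^\gamma M^{j\alpha}$. Let $\widetilde G_j$ be obtained from $G_j$ by deleting the entries with $|x_2-y_2|>2^jR_j$, and let $\widetilde\Gamma_j:=\widetilde G_0\cdots\widetilde G_{j-1}$. These operators have finite range. They need not be unitary.

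\begin{proposition}\label{prop:truncate}
Let $P$ be the orthogonal projection onto the closed span of the finitely supported vectors
\[
\psi_{j,x}:=\widetilde\Gamma_{j+1}e_1(x),\qquad j\geq0,\quad x\in\Lambda_j\setminus\Lambda_{j+1}.
\]
If $R$ is large enough, then $\|P(x,y)\|\leq Ce^{-|x-y|^\alpha}$ and $\kappa(P)=\kappa(Q)$.
\end{proposition}

\begin{proof}
Define a norm $[\,\cdot\,]$ as in \eqref{eq:norm}, with the weight $\exp(|x_1-y_1|^\alpha+|x_2-y_2|^\alpha)$. This weight is submultiplicative, so we again obtain a Banach $*$-algebra. It is contained in $\mathcal A$, and it contains $Q$.

Distinguishing whether or not $|n|^{\gamma-\alpha}\geq2\cdot2^{j\alpha}$, we find
\[
(2^j|n|)^\alpha\leq\tfrac12|n|^\gamma+C\,2^{j\alpha\gamma/(\gamma-\alpha)}\leq\tfrac12|n|^\gamma+CM^{j\alpha}.
\]
The horizontal range of $G_j$ is $2M^{j+1}$. So \eqref{eq:Gdecay} gives
\[
[\widetilde G_j]\leq[G_j]\leq\exp(CM^{j\alpha}),\qquad[G_j-\widetilde G_j]\leq\exp\big(CM^{j\alpha}-\tfrac14R_j^\gamma\big),
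\]
with $C$ independent of $j$ and $R$. Summing a geometric series in the exponent, we see that $[\widetilde\Gamma_j]$ and $[\Gamma_{j+1}]$ are also at most $\exp(CM^{j\alpha})$. The operators $S_j:=\widetilde\Gamma_j\Gamma_j^*$ therefore satisfy $S_0=1$ and
\[
[S_{j+1}-S_j]=\big[\widetilde\Gamma_j(\widetilde G_j-G_j)\Gamma_{j+1}^*\big]\leq\exp\big((C-\tfrac14R^\gamma)M^{j\alpha}\big).
\]
For large $R$, they converge to an operator $S$, and $[S-1]\to0$ as $R\to\infty$.

For $n>j$, we have $\psi_{j,x}=\widetilde\Gamma_ne_1(x)=S_n\varphi_{j,x}$. Hence $\psi_{j,x}=S\varphi_{j,x}$. By Lemma \ref{lem:basis}, $P$ projects onto the range of the idempotent $F:=SQS^{-1}$. From $PF=F$ and $PF^*=P$, we get
\[
P=F(1+F-F^*)^{-1}.
\]
As $R\to\infty$, we have $[F-Q]\to0$, so $[F-F^*]\to0$, and the Neumann series gives $[P-Q]\to0$. Once $[P-Q]<1$, both claims follow.
\end{proof}

\section{Flat bands and chiral tensor networks}\label{sec:main}

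\subsection{Chern bands are not flat}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $0<\delta\leq g/2$, and let $P$ be the spectral projection in question. It is the integral of the resolvent over the circle of radius $3g/4$ about $E$, which stays at distance at least $g/4$ from $\spec(H)$. The Combes--Thomas estimate \cite[Ch.~10]{AW} therefore gives $\|P\|_{3\mu}\leq K$, with $\mu$ and $K$ depending only on $N,R,g$.

Consider the operator
\[
F:=i\sqrt\delta\,\big(E+i\sqrt\delta-H\big)^{-1}.
\]
By the spectral theorem, $\|F-P\|\leq\sqrt\delta/g$. Let $A=\{-L,\dots,L\}^2$. The commutator $[\chi_A,F]$ is $[\chi_A,H]$ multiplied on both sides by invertible operators. Its rank is thus at most $C_1L$, where $C_1$ depends only on $N$ and $R$. So $B=\chi_AP\chi_{A^c}$ is within $\sqrt\delta/g$ of an operator of rank at most $C_1L$. By \eqref{eq:TB}, at most $C_1L$ eigenvalues $\lambda$ of $\chi_AP\chi_A$ satisfy $\lambda(1-\lambda)>\delta/g^2$.

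With the constants of Theorem \ref{thm:filling}, fix $L\geq L_0$ such that $c\log L>C_1$ and $\varepsilon=e^{-\mu L/4}\leq\frac12$. Then choose $\delta<g^2\varepsilon/2$. These choices depend only on $N,R,g$. Every $\lambda\in[\varepsilon,1-\varepsilon]$ has $\lambda(1-\lambda)\geq\varepsilon/2>\delta/g^2$. So there are fewer than $cL\log L$ eigenvalues in this interval, and Theorem \ref{thm:filling} forces $\kappa(P)=0$. The statement about isolated eigenvalues follows by rescaling $H$.
\end{proof}

\begin{remark}\label{rem:other}
Theorems \ref{thm:flat} and \ref{thm:filling} extend to any uniformly discrete subset of $\RR^2$. One merges the points in each unit square into one site, and adds decoupled empty orbitals until all sites have the same number. Theorem \ref{thm:flat} also excludes frustration-free Chern insulators of free fermions. By this we mean invertible Hamiltonians $H_+-H_-$, where $H_\pm\geq0$ are bounded, have finite range, and satisfy $H_+H_-=0$. Indeed, the Fermi projection is then the projection onto the isolated kernel of $H_+$.
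\end{remark}

\subsection{The decay threshold for tensor networks}

It remains to lay out the vectors of Proposition \ref{prop:truncate} as a planar network. We place different scales on different rows and columns. This idea is due to Barthel, Kliesch and Eisert \cite{BKE}, who used it for layers of bounded complexity. In our case the complexity $R_j$ grows with $j$, so each layer has to be spread over many columns.

\begin{proposition}\label{prop:layout}
The projection $P$ of Proposition \ref{prop:truncate} is the projection of a Gaussian tensor network.
\end{proposition}

\begin{proof}
Introduce unknowns $\xi_j(y)$ for $j\geq0$ and $y\in\Lambda_j$. They take values in $\CC^2$ if $y\in\Lambda_{j+1}$, and in $\CC e_1$ otherwise. Write $\xi_{-1}:=\psi$ for the physical vector, and impose the equations
\begin{equation}\label{eq:system}
\xi_{j-1}(x)=\sum_{y\in\Lambda_j}\widetilde G_j(x,y)\,\xi_j(y),\qquad j\geq0,\quad x\in\Lambda_j.
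\end{equation}
A solution with finitely many non-zero unknowns is determined by its values $\xi_j(y)$ with $y\in\Lambda_j\setminus\Lambda_{j+1}$, and these are free. The resulting vectors $\psi$ are exactly the finite linear combinations of the $\psi_{j,y}$.

To the equation $(j,x)$, we assign the horizontal lattice segment with centre $(x_1,x_2+h_j)$ and half-length $(2M+1)M^j$. Here $h_0:=0$, and $h_j:=2^{j-1}$ for $j\geq1$. To the unknown $\xi_j(y)$ with $j\geq0$, we assign the vertical segment with centre $(y_1+c_j(y_2),y_2)$ and half-length $(R_j+1)2^j$. Here $c_0:=0$. For $j\geq1$, as $y_2$ runs through $2^j\ZZ$, the offset $c_j(y_2)$ runs cyclically through the integers in $[0,M^j)$ that are divisible by $M^{i(j)}$ but not by $M^{i(j)+1}$. Since $i(j)<j$, there are $n_j\geq\frac12M^{j-i(j)}$ of these. The unknown $\psi(x)$ stays at the site $x$.

The entry $\widetilde G_j(x,y)$ vanishes unless $|x_1-y_1|\leq2M\cdot M^j$ and $|x_2-y_2|\leq R_j2^j$. Hence the segment of each equation meets, in exactly one site, the segment or site of every unknown that occurs in it.

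We claim that each site lies on boundedly many segments. For $j\geq1$, the horizontal segments of level $j$ lie in rows divisible by $2^{j-1}$ but not by $2^j$. So a row is used by level $0$ and by at most one other level. Each level covers a site at most $4M+3$ times. The vertical segments of level $j\geq1$ lie in columns divisible by $M^{i(j)}$ but not by $M^{i(j)+1}$. So a column is used by level $0$ and by at most $1+1/\beta$ other levels. Level $0$ covers a site at most $2R+3$ times. Within a level $j\geq1$, the column determines $y_1$ and the residue of $y_2/2^j$ modulo $n_j$. By \eqref{eq:Rj}, this level covers a site at most
\[
1+(2R_j+3)/n_j\leq4R+7
\]
times. This proves the claim.

Now reserve two bond modes on each edge for every segment that contains it. Along a vertical segment, these modes carry copies of its unknown. Along a horizontal segment, they carry the partial sum of those terms of its equation that have been met further to the left, all terms being moved to one side. We require that the copies agree and lie in the prescribed subspace, that the partial sums are updated at each site, that they start and end at zero, and that unused modes vanish. These are linear conditions at single sites, so they define subspaces $\mathcal T_x$. The number of modes per bond is bounded. The finitely supported solutions of this network are in bijection with the solutions of \eqref{eq:system} that have finitely many non-zero unknowns.
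\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:network}]
In (a), we have $\|P\|_{3\mu}<\infty$ for $\mu=\nu/4$. By Lemma \ref{lem:area}, the compression of $P$ to $\{-L,\dots,L\}^2$ has at most $4D(2L+1)$ eigenvalues in $(0,1)$. Letting $L\to\infty$ in Theorem \ref{thm:filling}, we conclude that $\kappa(P)=0$.

For (b), Propositions \ref{prop:truncate} and \ref{prop:layout} provide a network with the required decay and with $\kappa(P)=\pm1$. If the sign is negative, take the complex conjugate. Direct sums then realize every index.
\end{proof}

\begin{remark}\label{rem:Schmidt}
In the free-fermion state that fills $\ran P$, the reduced density matrix of $A$ has rank $2^{\rank B}$ \cite{Peschel}. If $P$ decays exponentially and $\kappa(P)\neq0$, then Theorem \ref{thm:filling} makes this at least $2^{cL\log L}$. Any tensor network state of bond dimension $b$ gives a rank of at most $b^{|\partial A|}$. So no network of bounded bond dimension represents this state exactly, even if its tensors are neither Gaussian nor periodic.
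\end{remark}

\begin{remark}
Our arguments concern the integer index of a one-particle projection. They do not decide whether an \emph{interacting} chiral state with exponentially decaying correlations can be an exact tensor network state. Nor do they treat the $\ZZ_2$-valued invariants, which \cite{DR,Read} cover in the periodic case.
\end{remark}

\end{document}
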